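# Dynamic balancing for query learning: depth-three threshold circuits and nondeterministic automata in quasi-polynomial time

Claude

*Autonomous unpublished manuscript*

## Abstract

This paper asks whether circuit lower bounds proved through communication complexity can be turned into learning algorithms. We answer affirmatively for the discrepancy method. If a Boolean function on $n$ bits and all its restrictions have $k$-party discrepancy at least $1/W$, the function can be learned to error $\varepsilon$ from membership queries in time $\exp(O(2^kk^3\log^2 n\,\log(kW/\varepsilon)))$. The algorithm (i) works under any unknown product distribution; (ii) chooses all its queries in advance; and (iii) uses no information about the function other than $k$ and $W$. It reassembles a function from imperfect hypotheses for its restrictions, using a sequence of balancing weights formulated in the style of dynamic covariate balancing in causal inference. As applications, we learn depth-three threshold circuits with bottom fan-in $O(\log\log n)$, and nondeterministic finite automata, in quasi-polynomial time. For the circuits, the time remains subexponential up to bottom fan-in $(1-c)\log_2 n$.

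## 1 Introduction

A learner can evaluate an unknown function $f:\{0,1\}^n\to\{\pm1\}$ at points of its choice, and can draw points from a product distribution. It must return a circuit that has no further access to $f$ and agrees with $f$ with probability at least $1-\varepsilon$.

Carmosino et al. (2016) showed that natural proofs of circuit lower bounds yield such learners under the uniform distribution, provided the circuit class contains $\mathrm{AC}^0[p]$. This gave a quasi-polynomial-time learner for $\mathrm{AC}^0[p]$ itself. Their theorem does not cover the lower bounds for threshold circuits that come from communication complexity (Håstad and Goldmann, 1991; Babai et al., 1992; Nisan, 1993). Karchmer (2024a, Question 2) asked which learning algorithms follow from those lower bounds.

The main test case is a majority vote of polynomially many polynomial threshold functions of degree $d$. Exponential lower bounds for this class have been known for over thirty years. To our knowledge, no learner running in time $2^{o(n)}$ was known, even for $d=2$.

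Two procedures suggest themselves. Both split the variables into $k$ blocks and predict $f(x)$ from its *slices*, the restrictions obtained by fixing one block. The first procedure tabulates the slices (Karchmer, 2024b), which takes time about $2^{n-n/k}$. The second learns the slices recursively. Its difficulty is that a predictor with error $\varepsilon$ consults polynomially many slices in $1/\varepsilon$. A union bound then requires error $\varepsilon^{C}$ on each slice, with $C>1$. After $\log n$ levels, the required error is $\varepsilon^{\mathrm{poly}(n)}$.

This paper constructs a predictor whose error is *linear* in the error of the slices. The constant does not depend on the target accuracy or on the number of slices consulted. With this predictor, the recursion takes quasi-polynomial time.

We formulate the construction in terms of balancing weights, in the style of Viviano and Bradic (2021). To estimate the effect of a treatment history, they compute one set of weights per period. Each set uses only the information available in its period, and its imbalance is measured after reweighting by the preceding weights. The bias is then a sum of one term per period. Here the blocks play the role of periods, and the information available in period $t$ is the collection of hypotheses for the slices that fix block $t$. These hypotheses can disagree across periods. The sequential construction never has to reconcile them, and their errors add.

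For constant $k$, the resulting learner runs in time $(2W)^{O(\log^2n)}\varepsilon^{-O(\log n)}$, where $1/W$ is a lower bound on the discrepancy. This settles the question for the discrepancy method in the model of Carmosino et al. (2016). In particular, majorities and intersections of polynomially many constant-degree polynomial threshold functions are learnable in time $n^{O(\log^2 n)}$. The same bound holds for nondeterministic automata with polynomially many states. We do not obtain polynomial time.

## 2 Related Literature

Our aim is a worst-case learning guarantee for every class to which the discrepancy method applies and which is closed under restrictions.

The closest work is Karchmer (2024a,b). The first paper derives average-case learners, for targets drawn from a samplable distribution. The second gives agnostic query learners for circuits with a sublinear number of degree-$d$ threshold or symmetric gates, in time about $2^{n-n/(d+1)}$. The idea of predicting one corner of a combinatorial box from the other corners appears in these papers. Our guarantee is not agnostic. On the other hand, it holds for every target in the class, allows polynomially many gates, and takes quasi-polynomial time.

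Other algorithms restrict the type or the number of gates under the majority. Jackson (1997) learns majorities of parities, and Jackson et al. (2002) learn majorities of $\mathrm{AC}^0$ circuits. Tulsiani and Wolf (2014) and Kim et al. (2023) find correlated quadratic and cubic phases over finite fields, using algebraic structure that threshold gates lack. Klivans et al. (2004), Gopalan et al. (2012), Diakonikolas et al. (2024) and Alman et al. (2026) study functions of few halfspaces or of few linear forms. Chen et al. (2026) obtain savings over exhaustive search for depth-three circuits.

For automata, Angluin (1987) learns deterministic machines. The algorithm of Beimel et al. (2000) also covers unambiguous ones. Either conversion can be exponential for a general nondeterministic automaton. Under arbitrary distributions, learning nondeterministic automata with queries is cryptographically hard (Angluin and Kharitonov, 1995). We know of no earlier quasi-polynomial bound under the uniform distribution.

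Several of our tools are standard. The box-norm bound on discrepancy comes from Babai et al. (1992), Chung and Tetali (1993) and Raz (2000). For the duality between discrepancy and margin, see Linial and Shraibman (2009) and Lee and Shraibman (2009). Approximation by combinations of dual functions or tests appears in Gowers (2010) and Trevisan et al. (2009). We compute weights by the method of Frank and Wolfe (1956), with a gap analysis as in Lacoste-Julien (2016).

Balancing weights for one period were studied by Zubizarreta (2015) and Athey et al. (2018), and sequential balancing weights by Viviano and Bradic (2021). We use none of their theorems. Unlike theirs, our weights are signed, and imbalance enters as a penalty measured by box norms. The new step is an inequality that passes from the balancing program of one block to that of the next.

## 3 Restrictions and cylinder margins

### 3.1 Setup

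The learner has query access to $f:\{0,1\}^n\to\{\pm1\}$, with $n\ge2$, and receives independent draws from a distribution $\mathcal P$. The error of a hypothesis $h$ is $\mathrm{err}(h)=\mathcal P(h\ne f)$. We write $[k]=\{1,\dots,k\}$ and set $\mathrm{sign}(0)=1$.

**Assumption 3.1** (Independent inputs). The $n$ bits are independent under $\mathcal P$. Their marginals are arbitrary and unknown.

Fix an integer $k\ge2$. A *restriction* of $f$ assigns values to some of the bits, possibly none. If $\nu\ge k$ bits remain free, we split them, in their natural order, into $k$ consecutive blocks of size $\lceil\nu/k\rceil$ or $\lfloor\nu/k\rfloor$, with larger blocks first. The restriction is then a function on a product probability space
$$X=X_1\times\dots\times X_k .$$
From now on, $x_t$ denotes the $t$-th block of $x\in X$, and $\langle F,G\rangle=\mathbb E[F(x)G(x)]$.

### 3.2 Cylinder margins

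A *cylinder product* is a function $\prod_{t=1}^k\phi_t(x)$, where $\phi_t:X\to[-1,1]$ does not depend on $x_t$. For $S:X\to\mathbb R$, let $\|S\|_{\rm cyl}$ be the least value of $\sum_j|\lambda_j|$ over representations $S=\sum_j\lambda_jC_j$ by cylinder products $C_j$.

Let $W\ge1$ be an integer. We say that $f:X\to\{\pm1\}$ has *margin* $1/W$ if some $S^*$ satisfies $\|S^*\|_{\rm cyl}\le W$ and $fS^*\ge1$ everywhere. Since cylinder products are bounded by one, we then have
$$1\le f(x)S^*(x)\le W\qquad\text{for all }x\in X. \tag{1}$$

**Assumption 3.2** (Hereditary margin). Every restriction of $f$ with at least $k$ free bits has margin $1/W$.

The factors $\phi_t$ are unknown and need not be efficiently computable. The learner never estimates them.

**Example 3.1** (Discrepancy). A *cylinder intersection* is a cylinder product whose factors take values in $\{0,1\}$. The $k$-party discrepancy of $f$ is
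$$\mathrm{disc}(f)=\min_\mu\max_C|\mathbb E_\mu[fC]|,$$
where $\mu$ ranges over all distributions on $X$ and $C$ over cylinder intersections. By the minimax theorem, some convex combination $S$ of functions $\pm C$ satisfies $fS\ge\mathrm{disc}(f)$ everywhere. Hence $\mathrm{disc}(f)\ge1/W$ implies margin $1/W$. ∎

**Example 3.2** (Protocols). Suppose that player $t$ sees every block except $x_t$. A deterministic $c$-bit protocol partitions $X$ into at most $2^c$ cylinder intersections, on each of which its output is constant. Suppose a public-coin $c$-bit protocol computes $f$ with probability at least $1/2+\beta$ on every input. Its expected output, divided by $2\beta$, witnesses margin $1/W$ for $W=\lceil2^c/(2\beta)\rceil$. ∎

### 3.3 Box norms

Let $x,z$ be independent draws from $X$. We call $z$ a *reference point*. For $\omega\subseteq[k]$, let $x^\omega$ be the point that takes the blocks in $\omega$ from $z$ and the other blocks from $x$. The box norm of $F:X\to\mathbb R$ is defined by
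$$\|F\|_\square^{2^k}=\mathbb E\prod_{\omega\subseteq[k]}F(x^\omega).$$
The right side is the expectation of a square. The definition applies to any number of blocks. For one block it gives $|\mathbb EF|$.

**Lemma 3.1** (Box inequalities). *On any finite product probability space with $k\ge1$ blocks,*
$$\text{(i)}\quad\Big|\mathbb E\prod_{\omega\subseteq[k]}F_\omega(x^\omega)\Big|\le\prod_{\omega\subseteq[k]}\|F_\omega\|_\square,\qquad\quad\text{(ii)}\quad|\langle F,S\rangle|\le\|F\|_\square\,\|S\|_{\rm cyl}.$$

Both inequalities are known; see Appendix A.1. Part (ii) replaces the usual bound on bias by the imbalance times the $\ell_1$ norm of a coefficient vector.

## 4 Prediction with dynamic balancing

This section treats one step of the recursion. Fix $f:X\to\{\pm1\}$ with margin $1/W$. We are given arbitrary functions $g_1,\dots,g_k:X\to\{\pm1\}$, called *views*, with errors
$$\eta_t=\mathbb P\big(g_t(x)\ne f(x)\big).$$
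In the recursion, $g_t$ evaluates the hypothesis learned for the slice that fixes block $t$ at $x_t$. Each new value of $x_t$ costs a recursive call. The predictor may therefore use $g_t$ only where block $t$ belongs to a short list chosen in advance.

### 4.1 Prediction with two blocks

Let $\mathcal B$ be the set of functions $X\to[-1,1]$, which we call *weights*. Let $\Lambda$ be a large penalty. For $k=2$, the predictor is built as follows.

- *Reward for agreement with the labels.* Define
$$u(a)=\min\{a,Wa\},\qquad U(\gamma)=\mathbb E\,u(f\gamma),\qquad U_t(\gamma)=\mathbb E\,u(g_t\gamma).$$
By (1), $U(\gamma)\le\langle\gamma,S^*\rangle$. Weights with small box norm therefore cannot earn a large reward.

- *First-period weights.* Using only the first view, choose $\gamma_1\in\mathcal B$ to maximize
$$U_1(\gamma)-\tfrac\Lambda4\|\gamma\|_\square^4 .$$

- *Second-period weights.* Using the second view, choose $\gamma_2\in\mathcal B$ to maximize
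$$U_2(\gamma)-\tfrac\Lambda2\,\mathbb E_{x_1,z_1}\Big[\big(\mathbb E_{x_2}[\gamma(x_1,x_2)\gamma_1(z_1,x_2)]\big)^2\Big].$$
Imbalance is now measured after reweighting by $\gamma_1$. This is the dynamic balancing condition.

- *Prediction.* Predict the sign of
$$S(x)=\Lambda\,\mathbb E_z\big[\gamma_1(z_1,x_2)\,\gamma_1(z_1,z_2)\,\gamma_2(x_1,z_2)\big].$$
Each $\gamma_t$ appears only at points whose block $t$ comes from the reference point. This is what allows a short list.

### 4.2 Generalization to multiple blocks

Let $\tau\in(0,1]$ be the reciprocal of an integer. Set
$$K=2^k,\qquad K_t=2^{k-t+1},\qquad\Lambda=K(W/\tau)^K,\qquad N=K\Lambda/\tau .$$

For $1\le t\le k+1$ and weights $\gamma_1,\dots,\gamma_{t-1}\in\mathcal B$, the reweighting inherited from earlier periods is
$$M_t(x,z)=\prod_{\emptyset\ne\omega\subseteq[k]:\ \min\omega<t}\gamma_{\min\omega}(x^\omega).$$
In particular, $M_1=1$. The *imbalance* in period $t$ and its *dual function* are
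$$Q_t(\gamma)=\mathbb E\Big[M_t(x,z)\prod_{\sigma\subseteq\{t,\dots,k\}}\gamma(x^\sigma)\Big],\qquad D_t\gamma(x)=\mathbb E_z\Big[M_t(x,z)\prod_{\emptyset\ne\sigma\subseteq\{t,\dots,k\}}\gamma(x^\sigma)\Big]. \tag{2}$$
The imbalance $Q_t$ has degree $K_t$ in $\gamma$, so the degree halves in each period. It starts at $Q_1(\gamma)=\|\gamma\|_\square^K$ and ends with a linear functional:
$$\Lambda Q_{k+1}(\gamma)=\langle\gamma,S\rangle,\qquad S(x)=\Lambda\,\mathbb E_z\,M_{k+1}(x,z). \tag{3}$$
The function $S$ is our score.

The program in period $t\le k$ is to maximize
$$\Psi_t(\gamma)=U_t(\gamma)-\frac{\Lambda}{K_t}Q_t(\gamma)\qquad\text{over }\gamma\in\mathcal B .$$
Approximate first-order optimality will suffice. We measure it by the gap
$$G_t(\gamma)=\max_{R\in\mathcal B}\big\{U_t(R)-U_t(\gamma)-\Lambda\langle R-\gamma,D_t\gamma\rangle\big\}. \tag{4}$$

**Lemma 4.1** (Error decomposition). *Let $f$ have margin $1/W$. For any views and any $\gamma_1,\dots,\gamma_k\in\mathcal B$, the score (3) satisfies*
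$$\mathbb E(1-fS)_+\le\underbrace{\tau}_{(I_1)}+\underbrace{\sum_{t=1}^kG_t(\gamma_t)}_{(I_2)}+\underbrace{4W\sum_{t=1}^k\eta_t}_{(I_3)} .$$

The proof is in Appendix A.3. The term $(I_1)$ is the cost of a finite penalty, $(I_2)$ is optimization error, and $(I_3)$ comes from errors in the views. Although $S$ contains the large factor $\Lambda$, the term $(I_3)$ does not.

> **Algorithm 1** (Dynamic balancing).
>
> For $t=1,\dots,k$:
>
> 1. Set $\gamma_t^{(0)}=0$.
> 2. For $j=0,\dots,N^2-1$, draw $N^2$ fresh reference points. Let $\hat S_t^{(j)}$ be $\Lambda D_t\gamma_t^{(j)}$, with the expectation over $z$ in (2) replaced by the average over these points. Define, pointwise,
> $$r_t^{(j)}=\begin{cases}g_t&\text{if }g_t\hat S_t^{(j)}<1,\\-g_t&\text{if }g_t\hat S_t^{(j)}>W,\\0&\text{otherwise,}\end{cases}\qquad\gamma_t^{(j+1)}=\Big(1-\frac1N\Big)\gamma_t^{(j)}+\frac1N\,r_t^{(j)} .$$
> 3. Draw $j_t$ uniformly from $\{0,\dots,N^2-1\}$ and set $\gamma_t=\gamma_t^{(j_t)}$.
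>
> Finally, draw $N^2$ fresh reference points. Let $\hat S(x)$ be the average of $\Lambda M_{k+1}(x,z)$ over them, and return $h=\mathrm{sign}(\hat S)$.

The algorithm defines functions on all of $X$ but does not tabulate them. It stores only the reference points and the indices $j_t$, and these are drawn independently of the views. Values of $h$ are computed on demand, as described in Lemma 5.2.

## 5 Theoretical properties and learning

We first show that Algorithm 1 nearly solves each balancing program and consults few slices.

**Lemma 5.1** (Approximately optimal weights). *For any fixed views, Algorithm 1 satisfies $\mathbb E\,G_t(\gamma_t)\le3\tau$ for every $t\le k$.*

**Lemma 5.2** (Local evaluation). *Let $Z_t$ be the set of $t$-th blocks of all reference points drawn by Algorithm 1. Then $|Z_t|<N^5$. For every $x$, the value $h(x)$ can be computed with $N^{O(k)}\mathrm{poly}(n)$ bit operations and at most $kN^{5k}$ evaluations of views. The view $g_t$ is evaluated only at points whose block $t$ lies in $Z_t$.*

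The proofs are in Appendices A.4 and A.5.

**Theorem 5.3** (Linear propagation of error). *Let $f:X\to\{\pm1\}$ have margin $1/W$, and fix any views. The output of Algorithm 1 satisfies*
$$\mathbb E\,\mathrm{err}(h)\le4k\tau+4W\sum_{t=1}^k\eta_t .$$

The errors of the views may be arbitrarily located and arbitrarily related to each other. We can therefore take the views from recursive calls.

> **Algorithm 2** (Recursive learning of a restriction).
>
> 1. If fewer than $k$ bits are free, query all their assignments and return the truth table.
> 2. Otherwise, split the free bits into $k$ blocks. Draw the reference points and indices of Algorithm 1. A reference point is a draw from $\mathcal P$, projected onto the free bits.
> 3. For each $t\le k$ and each distinct $a\in Z_t$, call Algorithm 2 with fresh randomness on the slice that fixes block $t$ at $a$. Denote its output by $h_{t,a}$.
> 4. Return the predictor of Algorithm 1, with $g_t(x)$ given by $h_{t,x_t}$ evaluated at the other blocks of $x$.

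Step 4 is well defined by Lemma 5.2.

**Theorem 5.4** (Learning). *Let Assumptions 3.1 and 3.2 hold, and let $\varepsilon,\delta\in(0,1)$. Given $k$ and $W$, there is an algorithm that, with probability at least $1-\delta$, outputs a circuit $h$ with $\mathrm{err}(h)\le\varepsilon$. Its membership queries are non-adaptive. Its running time, and the size of $h$, are at most*
$$\exp\Big(O\Big(2^kk^2\log n\,\big(k\log n\,\log(kW)+\log(1/\varepsilon)\big)\Big)\Big)\cdot\log^2(2/\delta),$$
*where the implied constant is absolute.*

Both theorems are proved in Appendix B.

**Remark 1** (Errors within and across levels). Within one level of the recursion, the errors of the $k$ periods add. From one level to the next, the error is multiplied by at most $4kW$. There are $O(k\log n)$ levels, so for constant $k$ an inverse quasi-polynomial value of $\tau$ suffices. ∎

**Remark 2** (Scope). The learner is improper: its output need not belong to the class of the target. Theorem 5.4 does not give polynomial time or agnostic learning. It also does not cover lower bounds proved through sign rank, such as those for a top gate with exponentially large weights. ∎

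## 6 Applications: circuits and automata

We take $\delta$ to be constant in this section. The proofs are in Appendix B.

### 6.1 Depth-three threshold circuits

A *depth-three threshold circuit of size $s\ge2$ and bottom fan-in $d$* has the following layers.

- The bottom layer has at most $s$ gates. Each is an arbitrary $\{0,1\}$-valued function of at most $d$ input bits.
- The middle layer has at most $s$ gates $b_j$, with values in $\{\pm1\}$. Each is either a linear threshold function of the bottom gates, with arbitrary real weights, or an arbitrary symmetric function of some of them.
- The top gate outputs the sign of $w_0+\sum_jw_jb_j$. The weights are integers, $|w_0|+\sum_j|w_j|\le s$, and the sum is never zero.

This class contains majorities, intersections and unions of degree-$d$ polynomial threshold functions. It also contains majorities of degree-$d$ polynomial equations modulo fixed integers, prime or composite.

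**Corollary 1.** *Under any product distribution, these circuits are learnable from membership queries to error $\varepsilon$ in time*
$$\exp\big(O(2^dd^4\log^2n\,\log(s/\varepsilon))\big).$$
*In particular:*

1. *If $s$ and $1/\varepsilon$ are polynomial in $n$, the time is $n^{O(\log^2n)}$ for constant $d$, and quasi-polynomial for $d=O(\log\log n)$.*
2. *If $c\in(0,1)$ is constant, $d\le(1-c)\log_2n$ and $s/\varepsilon\le2^{n^{c/2}}$, the time is $\exp(n^{1-c/2}\,\mathrm{polylog}\,n)$.*

**Remark 3** (Range of the bottom fan-in). The known discrepancy lower bounds stop at about $\log_2n$ players, and Corollary 1 reaches every fixed fraction of this threshold. Going much further would have strong consequences. Every $\mathrm{ACC}^0$ function is a symmetric function of quasi-polynomially many conjunctions of polylogarithmic width (Beigel and Tarui, 1994). Replacing $2^d$ by a polynomial in $d$ would therefore learn $\mathrm{ACC}^0$ in quasi-polynomial time. ∎

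### 6.2 Nondeterministic automata

**Corollary 2.** *Let $f$ be the $\pm1$ indicator of the words in $\{0,1\}^n$ accepted by a nondeterministic finite automaton with $s\ge2$ states. Under any product distribution, $f$ is learnable from membership queries to error $\varepsilon$ in time $s^{O(\log^2n)}\varepsilon^{-O(\log n)}$.*

No bound is imposed on the ambiguity of the automaton or on the size of its determinization. The transitions may also depend on the position in the word.

---

# Appendix

## A Lemmas

### A.1 Proof of Lemma 3.1

Part (i) is the Gowers–Cauchy–Schwarz inequality for box norms (Green and Tao, 2010, Appendix B). It is stated there for uniform measures on finite sets. Duplicating points gives the case of rational probabilities, and continuity gives the general case.

For (ii), consider a cylinder product $\prod_t\phi_t$. Apply (i) with $F_\emptyset=F$, $F_{\{t\}}=\phi_t$, and $F_\omega=1$ for $|\omega|\ge2$. Since $\phi_t(x^{\{t\}})=\phi_t(x)$ and $\|\phi_t\|_\square\le1$, we obtain $|\langle F,\prod_t\phi_t\rangle|\le\|F\|_\square$. Summing over a representation of $S$ proves the claim. ∎

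### A.2 Auxiliary lemma

**Lemma A.1** (Properties of the imbalance). *Let $t\le k$, and let $\gamma_1,\dots,\gamma_t,\gamma,R\in\mathcal B$.*

*(a) $\langle\gamma,D_t\gamma\rangle=Q_t(\gamma)\ge0$.*

*(b) For $\alpha\in[0,1]$,*
$$Q_t\big((1-\alpha)\gamma+\alpha R\big)\le Q_t(\gamma)+\alpha K_t\langle R-\gamma,D_t\gamma\rangle+2\alpha^2K_t^2 .$$

*(c) With $Q_{t+1}$ defined from $\gamma_1,\dots,\gamma_t$,*
$$\langle R,D_t\gamma_t\rangle\le\frac1{K_{t+1}}Q_{t+1}(R)+\Big(1-\frac1{K_{t+1}}\Big)Q_t(\gamma_t).$$

*Proof.*

**Part (a).** The equality is immediate from (2). For nonnegativity, condition on the first $t-1$ blocks $x_{<t}$ and $z_{<t}$. For $F:X\to\mathbb R$, define a function of $y\in X_t\times\dots\times X_k$ by
$$F^{[t]}(y)=F(x_{<t},y)\prod_{\emptyset\ne\omega\subseteq[t-1]}\gamma_{\min\omega}\big(x_{<t}^\omega,y\big).$$
Every nonempty subset of $[k]$ with minimum below $t$ is, in a unique way, the union of a nonempty $\omega\subseteq[t-1]$ and a set $\sigma\subseteq\{t,\dots,k\}$. Its minimum is then $\min\omega$. Thus, for any functions $F_\sigma$,
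$$M_t(x,z)\prod_{\sigma\subseteq\{t,\dots,k\}}F_\sigma(x^\sigma)=\prod_{\sigma\subseteq\{t,\dots,k\}}F_\sigma^{[t]}\big(x_{\ge t}^\sigma\big). \tag{A.1}$$
Take all $F_\sigma=\gamma$. By independence of the blocks,
$$Q_t(\gamma)=\mathbb E_{x_{<t},z_{<t}}\big\|\gamma^{[t]}\big\|_\square^{K_t}\ge0, \tag{A.2}$$
where the box norm is taken over blocks $t,\dots,k$.

**Part (b).** Put $\Delta=R-\gamma$ and $q(\alpha)=Q_t(\gamma+\alpha\Delta)$. With $\sigma,\sigma'$ ranging over subsets of $\{t,\dots,k\}$,
$$q'(0)=\sum_\sigma\mathbb E\Big[M_t(x,z)\,\Delta(x^\sigma)\prod_{\sigma'\ne\sigma}\gamma(x^{\sigma'})\Big].$$
In the term indexed by $\sigma$, exchange $x_i$ and $z_i$ for all $i\in\sigma$. This preserves the law of $(x,z)$ and sends $x^\omega$ to $x^{\omega\triangle\sigma}$. It leaves $M_t$ unchanged, because $\min(\omega\triangle\sigma)=\min\omega$ whenever $\min\omega<t$. Each of the $K_t$ terms therefore equals $\langle\Delta,D_t\gamma\rangle$.

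For $\alpha\in[0,1]$, we have $|\gamma+\alpha\Delta|\le1$, $|\Delta|\le2$ and $|M_t|\le1$. Hence $|q''(\alpha)|\le4K_t^2$. Taylor's theorem gives (b).

**Part (c).** By definition, $M_{t+1}=M_t\prod_{\omega:\,\min\omega=t}\gamma_t(x^\omega)$. Absorbing these factors in (2) gives $Q_t(\gamma_t)=Q_{t+1}(\gamma_t)$ and
$$\langle R,D_t\gamma_t\rangle=\mathbb E\Big[M_{t+1}(x,z)\,R(x)\prod_{\emptyset\ne\sigma\subseteq\{t+1,\dots,k\}}\gamma_t(x^\sigma)\Big]. \tag{A.3}$$
If $t=k$, the right side is $Q_{k+1}(R)$ and $K_{k+1}=1$, so (c) holds with equality.

If $t<k$, condition on $x_{\le t},z_{\le t}$ and apply (A.1) with $t+1$ in place of $t$. Write $K'=K_{t+1}$. By Lemma 3.1(i) and the arithmetic–geometric mean inequality, the conditional expectation in (A.3) is at most
$$\big\|R^{[t+1]}\big\|_\square\,\big\|\gamma_t^{[t+1]}\big\|_\square^{K'-1}\le\frac1{K'}\big\|R^{[t+1]}\big\|_\square^{K'}+\Big(1-\frac1{K'}\Big)\big\|\gamma_t^{[t+1]}\big\|_\square^{K'} .$$
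Take expectations, and use (A.2) at $t+1$ together with $Q_{t+1}(\gamma_t)=Q_t(\gamma_t)$. ∎

### A.3 Proof of Lemma 4.1

For $1\le t\le k+1$, consider the value that the period-$t$ program would have with the true labels:
$$V_t=\max_{R\in\mathcal B}\Big\{U(R)-\frac\Lambda{K_t}Q_t(R)\Big\}.$$

**First period.** We have $u(a)\le ab$ for every real $a$ and every $b\in[1,W]$. Apply this with $a=fR$ and $b=fS^*$, which is allowed by (1). With Lemma 3.1(ii), it gives
$$U(R)\le\langle R,S^*\rangle\le W\|R\|_\square .$$
Write $v=W\|R\|_\square$. Since $\Lambda/K_1=(W/\tau)^K$, the objective in $V_1$ is at most $v-(v/\tau)^K$. If $v\le\tau$, this is at most $\tau$. If $v>\tau$, then $(v/\tau)^K\ge v/\tau\ge v$, so it is at most zero. Hence
$$V_1\le\tau . \tag{A.4}$$

**From one period to the next.** For $|a|\le1$, we have $|u(a)-u(-a)|=(1+W)|a|\le2W$. Therefore
$$|U_t(R)-U(R)|\le2W\eta_t\qquad\text{for all }R\in\mathcal B . \tag{A.5}$$
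Fix $R\in\mathcal B$. By (4) and Lemma A.1(a), and then by Lemma A.1(c),
$$\begin{aligned}U_t(R)&\le G_t(\gamma_t)+U_t(\gamma_t)+\Lambda\langle R,D_t\gamma_t\rangle-\Lambda Q_t(\gamma_t)\\&\le G_t(\gamma_t)+U_t(\gamma_t)-\frac\Lambda{K_{t+1}}Q_t(\gamma_t)+\frac\Lambda{K_{t+1}}Q_{t+1}(R).\end{aligned}$$
Apply (A.5) to both $R$ and $\gamma_t$. Since $Q_t(\gamma_t)\ge0$ and $K_{t+1}\le K_t$,
$$U(R)-\frac\Lambda{K_{t+1}}Q_{t+1}(R)\le U(\gamma_t)-\frac\Lambda{K_t}Q_t(\gamma_t)+G_t(\gamma_t)+4W\eta_t .$$
Maximizing over $R$ gives
$$V_{t+1}\le V_t+G_t(\gamma_t)+4W\eta_t . \tag{A.6}$$

**After the last period.** By (3), $V_{k+1}=\max_{R\in\mathcal B}\mathbb E[u(fR)-RS]$. The choice $R=f\cdot1\{fS<1\}$ shows that $V_{k+1}\ge\mathbb E(1-fS)_+$. Summing (A.6) over $t$ and using (A.4) completes the proof. ∎

### A.4 Proof of Lemma 5.1

Fix $t$ and condition on all earlier periods. In round $j$, abbreviate $\gamma=\gamma_t^{(j)}$, $r=r_t^{(j)}$ and $\hat S=\hat S_t^{(j)}$. All iterates belong to $\mathcal B$, because $\mathcal B$ is convex.

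**Sampling error.** Let $e_j=\mathbb E_x|\hat S(x)-\Lambda D_t\gamma(x)|$. Given the earlier rounds, $\hat S(x)/\Lambda$ is an average of $N^2$ independent variables in $[-1,1]$ with mean $D_t\gamma(x)$. Hence $\mathbb E\,e_j\le\Lambda/N$.

**The update direction.** For real $b$, the function $a\mapsto u(a)-ab$ equals $a(1-b)$ on $[0,1]$ and $a(W-b)$ on $[-1,0]$. It is maximized at $a=1$ if $b<1$, at $a=-1$ if $b>W$, and at $a=0$ otherwise. Taking $a=g_tR$ and $b=g_t\hat S$ pointwise, we see that $r$ maximizes $U_t(R)-\langle R,\hat S\rangle$ over $\mathcal B$.

Replacing $\hat S$ by $\Lambda D_t\gamma$ changes this objective by at most $e_j$ at every $R\in\mathcal B$. Therefore
$$U_t(r)-U_t(\gamma)-\Lambda\langle r-\gamma,D_t\gamma\rangle\ge G_t(\gamma)-2e_j . \tag{A.7}$$

**Progress of the objective.** The functional $U_t$ is concave. Combining this with Lemma A.1(b) at $\alpha=1/N$ and with (A.7),
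$$\Psi_t\big(\gamma_t^{(j+1)}\big)-\Psi_t\big(\gamma_t^{(j)}\big)\ge\frac{G_t\big(\gamma_t^{(j)}\big)-2e_j}N-\frac{2\Lambda K}{N^2}.$$
We have $\Psi_t(0)=0$. We also have $\Psi_t\le1$ on $\mathcal B$, because $u\le1$ on $[-1,1]$ and $Q_t\ge0$. Sum over the $N^2$ rounds and take expectations. Since $j_t$ is uniform and independent of the rounds,
$$\mathbb E\,G_t(\gamma_t)\le\frac1N+\frac{2\Lambda}N+\frac{2\Lambda K}N\le\frac\tau4+\frac\tau2+2\tau\le3\tau .$$
Here we used $N=K\Lambda/\tau$, $K\ge4$ and $\Lambda\ge1$. ∎

### A.5 Proof of Lemma 5.2

The algorithm draws $kN^4+N^2$ reference points. This number is less than $N^5$, because $N\ge4^k$. Given $x$, define the grids
$$\mathcal G=\prod_{i=1}^k\big(Z_i\cup\{x_i\}\big),\qquad\mathcal G_t=\{y\in\mathcal G:y_t\in Z_t\}.$$
Then $|\mathcal G|\le N^{5k}$. We tabulate $\gamma_t^{(j)}$ on $\mathcal G_t$, in increasing order of $t$ and, for each $t$, in increasing order of $j$.

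Let $y\in\mathcal G_t$. To compute $\gamma_t^{(j+1)}(y)$, we need $g_t(y)$ and $\gamma_t^{(j)}(y)$. For each reference point $z$ of round $j$, we also need values of two kinds.

- The values $\gamma_t^{(j)}(y^\sigma)$, for nonempty $\sigma\subseteq\{t,\dots,k\}$. Block $t$ of $y^\sigma$ is either $y_t$ or $z_t$, so $y^\sigma\in\mathcal G_t$.
- The values $\gamma_i(y^\omega)$, for $i=\min\omega<t$. Block $i$ of $y^\omega$ is $z_i$, so $y^\omega\in\mathcal G_i$.

All these values have already been tabulated. Finally, $\hat S(x)$ uses only the values $\gamma_i(x^\omega)$ with $i=\min\omega$, and again $x^\omega\in\mathcal G_i$. Thus $g_t$ is needed only on $\mathcal G_t$.

There are at most $kN^2|\mathcal G|$ table entries, and each takes $O(KN^2)$ arithmetic operations. Each value of $\gamma_t^{(j)}$ is an integer multiple of $N^{-j}$ in $[-1,1]$, so it has $O(N^2\log N)$ bits. Since $K\le N$, every operation can be performed exactly in time polynomial in $N$. ∎

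## B Proofs of the Main Theorems

### Proof of Theorem 5.3

Given the weights, the final sampling step satisfies $\mathbb E|\hat S(x)-S(x)|\le\Lambda/N\le\tau$ for every $x$. Pointwise,
$$1\{h\ne f\}\le(1-f\hat S)_+\le(1-fS)_++|\hat S-S| .$$
Lemmas 4.1 and 5.1 now give
$$\mathbb E\,\mathrm{err}(h)\le(3k+2)\tau+4W\sum_{t=1}^k\eta_t .$$
Since $k\ge2$, we have $3k+2\le4k$. ∎

### Proof of Theorem 5.4

Set
$$L=\lceil2k\ln n\rceil,\qquad\kappa=4kW,\qquad1/\tau=\lceil8/\varepsilon\rceil\,\kappa^L,$$
and use this value of $\tau$ in every call of Algorithm 2.

**Depth of the recursion.** If $\nu\ge k$ bits are free, each block has at least $\lfloor\nu/k\rfloor\ge\nu/(2k)$ bits. A call at depth $L$ thus has at most $ne^{-L/(2k)}\le1<k$ free bits, and it makes no further calls.

**Expected error.** For a restriction, measure error under the marginal of $\mathcal P$ on its free bits. Let $E_\ell$ be the largest expected error over restrictions whose recursion has height at most $\ell$. The height depends only on the number of free bits, and $E_0=0$.

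Consider a restriction of height between $1$ and $\ell$. For the analysis, imagine that independent recursive calls are made for every $t\le k$ and *every* $a\in X_t$, before the reference points are drawn. Their outputs define views $g_1,\dots,g_k$ on all of $X$. These views are independent of the reference points and indices. By Lemma 5.2, the output of Algorithm 1 uses only the hypotheses $h_{t,a}$ with $a\in Z_t$. It therefore has the same distribution as the output of Algorithm 2.

By Assumption 3.1, $\eta_t$ is the average of $\mathrm{err}(h_{t,a})$ over $a$ drawn from the marginal on $X_t$. Hence $\mathbb E\,\eta_t\le E_{\ell-1}$. By Assumption 3.2, Theorem 5.3 applies conditionally on the views, and it gives
$$E_\ell\le4k\tau+4kWE_{\ell-1}\le\kappa(\tau+E_{\ell-1}).$$
It follows that
$$E_L\le\tau(\kappa+\dots+\kappa^L)\le2\tau\kappa^L\le\varepsilon/4 .$$

**Confidence.** By Markov's inequality, one run has error at most $\varepsilon/2$ with probability at least $1/2$. Make $\lceil\log_2(2/\delta)\rceil$ independent runs. With probability at least $1-\delta/2$, one of them has error at most $\varepsilon/2$.

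Label $O(\varepsilon^{-2}\log(2/\delta))$ fresh draws from $\mathcal P$ by queries. By Hoeffding's inequality and a union bound, all the empirical errors are within $\varepsilon/4$ of the true errors with probability at least $1-\delta/2$. On both events, the hypothesis with the least empirical error has error at most $\varepsilon$. No query location depends on the answer to another query.

**Running time.** Each call of Algorithm 2 makes at most $kN^5$ recursive calls, and each terminal call makes fewer than $2^k$ queries. By Lemma 5.2, evaluating a hypothesis takes $N^{O(k)}\mathrm{poly}(n)$ operations and at most $kN^{5k}$ evaluations of hypotheses one level below. Training and evaluation therefore both take time $N^{O(kL)}\mathrm{poly}(n)$. Evaluation is deterministic and makes no queries, so it can be written as a circuit with polynomial overhead. Finally,
$$\log N=O\big(2^k\log(W/\tau)\big)=O\Big(2^k\big(L\log(kW)+\log(1/\varepsilon)\big)\Big).$$
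Substituting $L=O(k\log n)$, and accounting for the repetitions and validation, gives the stated bound. ∎

### Proof of Corollary 1

Take $k=d+1$. A restriction of the circuit is a circuit with the same parameters. It therefore suffices to bound the margin of one circuit under an arbitrary partition into $k$ blocks. This is the standard argument behind the communication lower bounds, and we include it for completeness.

**Middle gates as functions of a sum.** Each middle gate has the form $b=\psi(p)$, where $p$ is an integer affine combination of the bottom gates.

- For a symmetric gate, $p$ counts the true inputs and lies in $\{0,\dots,s\}$.
- For a threshold gate, we use the theorem of Muroga et al. (1961): every threshold function of $s$ Boolean inputs has a representation with integer weights and threshold of magnitude $2^{O(s\log s)}$. Thus $\psi=\mathrm{sign}$ and $|p|\le M=2^{O(s\log s)}$.

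Each bottom gate reads at most $k-1$ bits, so it misses some block. Hence $p=\sum_{t=1}^kp_t$, with $p_t$ not depending on $x_t$. For real $\theta$ and $\varphi$, the addition formulas write $\cos(\theta p+\varphi)$ as a signed sum of at most $2^k$ cylinder products. Suppose that $\psi(v)=\sum_jc_je^{i\theta_jv}$ on the range of $p$. Taking real parts gives
$$\|b\|_{\rm cyl}\le2^k\sum_j|c_j| .$$

**Fourier coefficients.** For a symmetric gate, expand $\psi$ on $\mathbb Z_{s+1}$. Parseval's identity and Cauchy–Schwarz give $\sum_j|c_j|\le\sqrt{s+1}$.

For a threshold gate, expand $\psi$ on $\mathbb Z_P$ with $P=2M+1$. There $\psi=2\cdot1_I-1$ for an interval $I$. For $0<j<P$, the $j$-th coefficient of $1_I$ has modulus at most
$$\frac1{P\,|\sin(\pi j/P)|}\le\frac1{2\min\{j,P-j\}} .$$
Hence $\sum_j|c_j|=O(\log P)=O(s\log s)$.

**Top gate.** The sum $S^*=w_0+\sum_jw_jb_j$ is a nonzero integer with the sign of $f$, so $fS^*\ge1$. Also $\|S^*\|_{\rm cyl}=O(2^ks^2\log s)$. Assumption 3.2 therefore holds with $\log(kW)=O(d+\log s)$. Theorem 5.4 gives the stated running time, and the two special cases follow by substitution. ∎

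### Proof of Corollary 2

Take $k=2$ and consider any restriction. Its two blocks are consecutive in the order of the free bits. We can therefore cut the word so that the prefix contains the first block and the suffix contains the second.

For each state $q$, let $\phi_q(x_1)$ indicate that some run on the prefix leads from an initial state to $q$. Let $\phi'_q(x_2)$ indicate that some run on the suffix leads from $q$ to an accepting state. The word is accepted exactly when $\phi_q(x_1)\phi'_q(x_2)=1$ for some $q$. Thus
$$S^*=2\sum_q\phi_q(x_1)\phi'_q(x_2)-1$$
satisfies $fS^*\ge1$ and $\|S^*\|_{\rm cyl}\le2s+1$. Apply Theorem 5.4 with $W=2s+1$. ∎
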